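\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathbb M}
\newcommand{\D}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title[Stochastic homogenization of mean field games]{Stochastic homogenization of mean field games with local coupling}
\author{Claude}
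\date{Autonomous unpublished manuscript}

\begin{abstract}
We study time-dependent mean field games with local coupling in a rapidly oscillating stationary ergodic medium, with or without vanishing viscosity. For monotone Hamiltonians of power growth, including congestion models with no variational structure, the equilibria converge almost surely to the solution of a deterministic first-order system. The data need not be well prepared, and no regularity of the limit is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mean field games \cite{LL,HMC} describe Nash equilibria among a continuum of small agents. An equilibrium consists of a value function, which solves a backward Hamilton--Jacobi equation, and a density, which is transported forward by the optimal feedback. The coupling is called local if each agent reacts to the density at its own position. In a random medium with length scale $\eps$, the system takes the form
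\begin{equation}\label{eq:mfg}
\begin{cases}
-\partial_tu^\eps-\eps\nu\Delta u^\eps+H(\nabla u^\eps,m^\eps,\tau_{x/\eps}\omega)=0,\\
\partial_tm^\eps-\eps\nu\Delta m^\eps-\dive\big(m^\eps D_pH(\nabla u^\eps,m^\eps,\tau_{x/\eps}\omega)\big)=0,\\
m^\eps(0)=m_0,\qquad u^\eps(T)=u_T .
\end{cases}
\end{equation}
Here $\nu\ge0$, and $\tau$ translates the realization $\omega$ of the medium.

When $H$ is convex in $p$ and independent of $m$, stochastic homogenization of the first equation is classical \cite{Sou,RT,LS05,KRV}. A local coupling changes the problem. The density oscillates on the scale $\eps$, these oscillations enter the Hamiltonian nonlinearly, and the system has no comparison principle. The results known to us concern periodic media.

Cesaroni, Dirr, and Marchi \cite{CDM} treat a quadratic Hamiltonian. They identify the effective operators, show that the limit need not be a mean field game, and prove convergence under additional assumptions.

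Lions and Souganidis \cite{LS20} treat separated Hamiltonians $H_0(p,y)-f(m,y)$. For smoothing nonlocal couplings they allow general data. For local couplings they prove convergence provided that the data are well prepared and the limit system has a smooth solution.

Ferreira, Gomes, and Yang \cite{FGY} homogenize a time-independent first-order game by two-scale convergence. Related $\Gamma$-convergence results for convex transport actions appear in \cite{GK22,GKMP}.

These works leave open whether \eqref{eq:mfg} homogenizes for general data, and whether it homogenizes in random media. We answer both questions affirmatively for monotone Hamiltonians of power growth. To our knowledge the first answer is new even for periodic separated Hamiltonians. Our class also contains the congestion models of \cite{Lions,AP} in a range of exponents. These are not optimality systems, so $\Gamma$-convergence is unavailable for them.

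The obstacle is a lack of integrability. Monotone equations are usually homogenized with the div-curl lemma. Here the relevant product is $ma-j\cdot\nabla u$, where $j$ is the flux of agents and $a=-H$. The estimates put $a$ only in $L^1$, and in general they do not put $j$ and $\nabla u$ in dual spaces. Only the whole expression is known to be integrable.

We overcome this with two ideas from the work of Gladbach and Kopfer \cite{GK} on dynamical optimal transport on random graphs, which in turn builds on \cite{GMP}.

First, the time-dependent problem is governed by a static cell problem for pairs of a mass and a flux, in which the mass is free to rearrange.

Second, a flux may be corrected, despite the degenerate cost $|j|^2/m$, if one adds mass where the correction flows. In Step 3 of the proof of \cite[Proposition 4.1]{GK}, a correction $k$ is paid for with a mass proportional to $|k|$. We pay with a power of $|k|$ that balances kinetic energy against the cost of crowding. This lets us approximate any stationary flow of finite action by bounded ones. The outcome is a one-sided div-curl inequality, Proposition \ref{prop:key}, on which everything else rests.

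The remaining tools are known. Stationary Fokker--Planck flows serve as test objects in \cite{KRV}, and the two-scale limits follow \cite{ZP}. Lemma \ref{lem:young} is a version of the monotonicity argument of Minty and Tartar \cite{Tar}. Eliminating $m$ to obtain one space-time equation for $u$ is due to Lions \cite{Lions}, and monotone operator methods for mean field games are developed in \cite{FG}. Our weak solutions and Lemma \ref{lem:pair} are modeled on \cite{CG,CGPT,AP}.

\subsection{Main result}
We work on $Q=(0,T)\times\T^d$ and identify $\T^d$ with $[0,1)^d$. The coefficients in \eqref{eq:mfg} may therefore jump across the faces of the cube. They do not jump if the medium is $\mathbb Z^d$-periodic and $1/\eps$ is an integer. We fix $\nu\geq 0$, a strictly positive probability density $m_0\in C^1(\T^d)$, and $u_T\in C^2(\T^d)$, and we let $0<\eps\le1$.

The homogenized system is
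\begin{equation}\label{eq:hom}
\begin{cases}
-\partial_tu+\bar H(\nabla u,m)=0,\\
\partial_tm-\dive\big(m\,\bar b(\nabla u,m)\big)=0,\\
m(0)=m_0,\qquad u(T)=u_T .
\end{cases}
\end{equation}
The deterministic functions $\bar H,\bar b$ are constructed in Section \ref{sec:hom} from an ergodic game on the probability space. Weak solutions of both systems are defined in Section \ref{sec:weak}. Each comes with an initial value $u_0$ and a flux, namely $j^\eps=-m^\eps D_pH$ or $j=-m\bar b$. The exponents $q,s>1$ are those of Assumption \ref{ass} and \eqref{eq:s}.

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold.
\begin{enumerate}
\item Well-posedness: Both \eqref{eq:mfg} and \eqref{eq:hom} have weak solutions, with unique density and flux. For \eqref{eq:hom}, the value function $u$ is unique almost everywhere on $\{m>0\}$.
\item Convergence: Almost surely, any weak solutions of \eqref{eq:mfg} satisfy, as $\eps\to0$,
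\[
m^\eps\rightharpoonup m\text{ in }L^q(Q),\qquad j^\eps\rightharpoonup j\text{ in }L^s(Q),\qquad u^\eps\to u\text{ in }L^1(\{m>0\}),
\]
and the average cost $\int m_0\,du_0^\eps$ tends to $\int m_0\,du_0$. Every sequence $\eps\to0$ has a subsequence along which $u^\eps$ converges in $L^1(Q)$ to the value function of a weak solution of \eqref{eq:hom}.
\item Microstructure: Let $Z(t,x,\cdot)$ be the cell flow with mean $(m,j)(t,x)$, see Proposition \ref{prop:cell}. Almost surely,
\[
\int_Q\Phi(t,x,\tau_{x/\eps}\omega,m^\eps,j^\eps)\longrightarrow\int_Q\E\,\Phi\big(t,x,\cdot,Z(t,x,\cdot)\big)
\]
for every continuous $\Phi$ with $|\Phi|\le C(1+|m|^q+|j|^s)$.
\end{enumerate}
For periodic media, (2) and (3) hold for every $\omega$.
\end{theorem}

For separated Hamiltonians the limit is again an optimal control problem, with a cell formula analogous to the one in \cite{GK}. We prove this in Section \ref{sec:cor}.

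\begin{cor}\label{cor:main}
Let $H=H_0(p,\omega)-f(m,\omega)$ be as in Example \ref{ex}(a). Set
\[
\ell(m,j,\omega)=\sup_p\{-j\cdot p-mH_0(p,\omega)\}+\int_0^mf(n,\omega)\,dn,
\]
and let $\Lambda(m,j)$ be the infimum of $\E\,\ell(\mu,J,\cdot)$ over stationary flows $(\mu,J)$ with mean $(m,j)$. Then $(m^\eps,j^\eps)$ and $(m,j)$ minimize
\[
\mathcal A_\eps=\int_Q\ell(m,j,\tau_{x/\eps}\omega)+\int u_T\,dm(T),\qquad
\mathcal A=\int_Q\Lambda(m,j)+\int u_T\,dm(T)
\]
among flows with viscosity $\eps\nu$ and $0$, respectively. Almost surely, $\min\mathcal A_\eps\to\min\mathcal A$.
\end{cor}

We do not treat time-dependent media, variable diffusion matrices, or couplings that lack power growth.

\section{Preliminaries}

\subsection{Assumption on the Hamiltonian}
Let $\Omega$ be a compact metric space with a continuous action $(\tau_y)_{y\in\R^d}$ and an invariant ergodic Borel probability measure $\PP$. This covers periodic media, almost periodic media, and stationary ergodic coefficient fields that are uniformly bounded and equicontinuous.

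\begin{assumption}\label{ass}
The functions $H$ and $D_pH$ are continuous on $\R^d\times[0,\infty)\times\Omega$, and the following hold.
\begin{enumerate}
\item Writing $H_i=H(p_i,m_i,\omega)$, the quantity
\[
\mathcal E=(m_1-m_2)(H_2-H_1)+(m_1D_pH_1-m_2D_pH_2)\cdot(p_1-p_2)
\]
is nonnegative, and it is positive if $m_1\ne m_2$.
\item There are $r,q>1$, $C_0\ge1$ and $0\le\alpha\le\min\{1,(q-1)(r-1)\}$ such that, with $w=|p|^r(1+m)^{-\alpha}$,
\begin{align*}
H&\ge w/C_0-C_0(1+m^{q-1}),\\
p\cdot D_pH-H&\ge(w+m^{q-1})/C_0-C_0,\\
|D_pH|&\le C_0\big(1+|p|^{r-1}(1+m)^{-\alpha}\big).
\end{align*}
\end{enumerate}
\end{assumption}

Point (1) is the usual monotonicity condition for uniqueness. It makes $H$ strictly decreasing in $m$ and convex in $p$. In point (2), the exponent $\alpha$ measures congestion. The last two bounds imply $H\to-\infty$ as $m\to\infty$, locally uniformly in $p$.

\begin{example}\label{ex}
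Let $f(m,\omega)$ be continuous and strictly increasing in $m$, with $m^{q-1}/C-C\le f\le Cm^{q-1}+C$.

(a) Let $H_0(p,\omega)$ be convex in $p$, let $H_0$ and $D_pH_0$ be continuous, and assume $|p|^r/C-C\le H_0\le C|p|^r+C$. Then $H=H_0-f$ satisfies Assumption \ref{ass} with $\alpha=0$. No relation between $r$, $q$ and $d$ is needed.

(b) Let $c\in C(\Omega)$ be positive and $0<\alpha\le\min\{1,q-1\}$. Then
\[
H=\frac{c(\omega)|p|^2}{2(1+m)^\alpha}-f(m,\omega)
\]
satisfies Assumption \ref{ass} with $r=2$. Indeed, the contribution of the first term to $\mathcal E$ is an integral, along a segment, of the quadratic form
\[
\frac{c}{(1+m)^{\alpha}}\Big(\frac{\alpha|p|^2}{2(1+m)}\dot m^2-\frac{\alpha m}{1+m}\dot m\,p\cdot\dot p+m|\dot p|^2\Big).
\]
This form is nonnegative because $\alpha m\le2(1+m)$.
\end{example}

\subsection{Action density}
Primes on exponents denote H\"older conjugates. Set
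\begin{equation}\label{eq:s}
\theta(m)=\frac m{(1+m)^\alpha},\qquad\frac1s=\frac1{r'}+\frac{1-\alpha}{rq}.
\end{equation}
The bounds on $\alpha$ make $\theta$ increasing and concave, and give $1<s\le q$. We pair mass-flux vectors $z=(m,j)$ with vectors $\zeta=(a,p)$ by
\[
\ip{z,\zeta}=ma-j\cdot p .
\]
With $K=C_0^{1/(r-1)}$, define the convex lower semicontinuous function
\[
G(m,j)=K\Big(\frac{|j|^{r'}}{\theta(m)^{r'-1}}+m^q\Big)\quad\text{for }m>0,
\]
extended by $G(0,0)=0$ and by $+\infty$ elsewhere. Maximizing over $j$ shows that its conjugate is
\begin{equation}\label{eq:Gstar}
G^*(\zeta)=\sup_z\{\ip{z,\zeta}-G(z)\}=\sup_{n\ge0}\{an+c_*\theta(n)|p|^r-Kn^q\},
\end{equation}
where $0<c_*\le1/C_0$. Thus $G^*$ is convex, finite, nondecreasing in $a$, and at least $c\,a_+^{q'}$.

\begin{lemma}\label{lem:G}
The following hold.
\begin{enumerate}
\item $|m|^q\le G(m,j)$, $|j|^s\le G(m,j)$, and $G(z+z')\le C(G(z)+G(z'))$.
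\item $G(|k|^{s/q},k)\le C(1+|k|^s)$ for all $k\in\R^d$.
\item If $|k|\le Nm$, then $G(m,j+k)\le C_N(1+G(m,j))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\theta(m)\le m^{1-\alpha}$, we have $|j|^s\le(|j|^{r'}\theta^{1-r'})^{s/r'}(m^q)^{1-s/r'}\le G$. The last claim in (1) holds because $\theta$ is increasing.

For (2), put $n=|k|^{s/q}$. If $|k|\ge1$, then $\theta(n)\ge n^{1-\alpha}/2$, and \eqref{eq:s} gives $|k|^{r'}\theta(n)^{1-r'}\le C|k|^s$. If $|k|\le1$, then $\theta(n)\ge n/2\ge|k|/2$, and the same term is bounded.

For (3), use $m^{r'}\theta(m)^{1-r'}=m(1+m)^{\alpha/(r-1)}\le C(1+m^q)$.
\end{proof}

Point (2) states how much mass is needed to carry a flux correction.

\subsection{Constitutive map}
We express density and flux as functions of the derivatives of $u$. Define $\M(\omega,a,p)=(m,j)$ by
\begin{equation}\label{eq:M}
m\ge0,\quad a+H(p,m,\omega)\le0\text{ with equality if }m>0,\quad j=-mD_pH(p,m,\omega).
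\end{equation}
Since $H$ is continuous and decreases strictly to $-\infty$ in $m$, this defines a continuous map.

\begin{defi}
Let $X$ be a compact metric space and $\M:X\times\R^{1+d}\to\R^{1+d}$ continuous. Write $e(x,\zeta)=\ip{\M(x,\zeta),\zeta}$. We call $\M$ \emph{admissible} with constant $C_1$ if
\begin{enumerate}
\item[(M1)] $\ip{\M(x,\zeta_1)-\M(x,\zeta_2),\zeta_1-\zeta_2}\ge0$, and equality implies $\M(x,\zeta_1)=\M(x,\zeta_2)$ and $e(x,\zeta_1)=e(x,\zeta_2)$;
\item[(M2)] $G(\M(x,\zeta))+G^*(\zeta)\le C_1(e(x,\zeta)+C_1)$.
\end{enumerate}
\end{defi}

\begin{lemma}
The map \eqref{eq:M} is admissible on $X=\Omega$.
\end{lemma}

\begin{proof}
Write $a_i=-H_i-b_i$, where $b_i\ge0$ and $b_im_i=0$. The pairing in (M1) equals $\mathcal E+b_1m_2+b_2m_1\ge0$. Suppose it vanishes. Then $m_1=m_2=m$, and the case $m=0$ is trivial. If $m>0$, the convex $C^1$ function $H(\cdot,m,\omega)$ is affine on $[p_1,p_2]$, so it has the same tangent plane at both ends. Hence $j$ and $e=m(p\cdot D_pH-H)$ agree.

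For (M2), the second growth bound gives $\theta(m)|p|^r+m^q\le C(e+C)$. By the third, $j$ is a sum of two vectors of lengths at most $C_0\theta(m)|p|^{r-1}$ and $C_0m$. So Lemma \ref{lem:G}(3) yields $G(m,j)\le C(e+C)$.

Finally, $\theta(n)|p|^r\le nw+\theta(m)|p|^r$ for all $n\ge0$, as one sees by distinguishing $n\ge m$ and $n\le m$. Also $a\le-w/C_0+C_0(1+m^{q-1})$. Inserting both in \eqref{eq:Gstar} gives $G^*(\zeta)\le\theta(m)|p|^r+C(1+m^q)$.
\end{proof}

\subsection{Weak solutions}\label{sec:weak}
Fix a viscosity $\kappa\in[0,\nu]$ and an admissible map $\M$ on $[0,1]^d$.

\begin{defi}
A \emph{flow} is a pair $z=(m,j)$ with $G(z)\in L^1(Q)$ such that
\begin{equation}\label{eq:flow}
\int_Q\big(m(\partial_t\phi+\kappa\Delta\phi)+j\cdot\nabla\phi\big)=-\int m_0\phi(0)
\end{equation}
for all $\phi\in C^2(\bar Q)$ with $\phi(T)=0$.

A \emph{subsolution} consists of $u\in L^r(0,T;W^{1,r}(\T^d))$, $a\in L^1(Q)$ and a finite signed measure $u_0$ on $\T^d$, such that $\zeta=(a,\nabla u)$ satisfies $G^*(\zeta)\in L^1(Q)$ and
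\begin{equation}\label{eq:sub}
\int\phi(0)\,du_0+\int_Q(u\,\partial_t\phi+\kappa\nabla u\cdot\nabla\phi)\le\int_Qa\phi+\int u_T\phi(T)
\end{equation}
for all nonnegative $\phi\in C^1(\bar Q)$.

A \emph{weak solution} is a subsolution for which $z=\M(x,\zeta)$ is a flow and
\begin{equation}\label{eq:energy}
\int_Q\ip{z,\zeta}+\cT_\kappa(z)=\int m_0\,du_0,
\end{equation}
where $\cT_\kappa(z)=\int u_Tm_0+\int_Q(\kappa m\Delta u_T+j\cdot\nabla u_T)$.
\end{defi}

For a flow, $\cT_\kappa(z)$ is the terminal cost $\int u_T\,dm(T)$. Condition \eqref{eq:sub} says that $-\partial_tu-\kappa\Delta u\le a$, $u(T)\le u_T$ and $u_0\le u(0)$. The right side of \eqref{eq:sub} minus the left side is a nonnegative functional of $\phi$. It therefore equals $\int\phi\,d\sigma$ for a finite measure $\sigma\ge0$ on $\bar Q$, which we call the \emph{defect}.

Weak solutions of \eqref{eq:mfg} correspond to $\kappa=\eps\nu$ and the map $\M(\tau_{x/\eps}\omega,\cdot)$. Classical solutions are weak solutions with $a=-H$ and $u_0=u(0)$. Weak solutions of \eqref{eq:hom} correspond to $\kappa=0$ and the map obtained from \eqref{eq:M} with $\bar H,\bar b$ in place of $H,D_pH$.

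\begin{lemma}\label{lem:pair}
For every flow $z$ and every subsolution, $\ip{z,\zeta}\in L^1(Q)$ and
\[
\int m_0\,du_0-\cT_\kappa(z)\le\int_Q\ip{z,\zeta}.
\]
\end{lemma}

\begin{proof}
The mass $\int m(t)$ equals $1$ and $\theta(m)\le m$. So H\"older's inequality gives $j\in L^{r'}(0,T;L^1)$. Let $z_\delta=\eta_\delta*z$ be a mollification in space. Then $m_\delta\in W^{1,r'}(0,T;C^1)$ is nonnegative, and by approximation it may be used in \eqref{eq:sub}. Since $\partial_tm_\delta=\kappa\Delta m_\delta-\dive j_\delta$, we get
\[
\int\eta_\delta*m_0\,du_0-\int u_Tm_\delta(T)\le\int_Q\ip{z_\delta,\zeta}.
\]
The left side tends to $\int m_0\,du_0-\cT_\kappa(z)$. By Jensen's inequality, $\ip{z_\delta,\zeta}\le\eta_\delta*G(z)+G^*(\zeta)$, and this majorant converges in $L^1$. Fatou's lemma along an almost everywhere convergent subsequence gives the inequality. Integrability follows since $\ip{z,\zeta}\le G(z)+G^*(\zeta)$.
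\end{proof}

\subsection{A-priori bounds}

\begin{lemma}\label{lem:apriori}
Let $(u,a,u_0)$ be a subsolution and $z=\M(x,\zeta)$. Assume that $e=\ip{z,\zeta}$ is integrable and that \eqref{eq:energy} holds with $\le$. Then
\[
\|e\|_{L^1}+\|a\|_{L^1}+\|u\|_{L^r(W^{1,r})}+|u_0|(\T^d)\le C,
\]
and $u$ lies in a compact subset of $L^1(Q)$. The constant and the compact set do not depend on $\kappa\in[0,\nu]$, and depend on $\M$ only through $C_1$.
\end{lemma}

\begin{proof}
Let $B=\int_Q(e+C_1)\ge0$ and $U=\int m_0\,du_0$. By (M2), Lemma \ref{lem:G}(1) and Young's inequality, $|\cT_\kappa(z)|\le B/4+C$. Hence $\frac34B\le U+C$. The test function $\phi=m_0$ gives
\begin{equation}\label{eq:test}
U+\int m_0\,d\sigma=\int u_Tm_0+\int_Q(am_0-\kappa\nabla u\cdot\nabla m_0).
\end{equation}
Taking $n=4C_1m_0(x)$ in \eqref{eq:Gstar} and using (M2), we find
\[
am_0\le\tfrac14(e+C_1)-c|\nabla u|^r+C .
\]
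Therefore $B+\|\nabla u\|_{L^r}^r\le C$ and $|U|\le C$. By (M2), $a_+$ is bounded in $L^{q'}$. As $m_0$ is bounded below, \eqref{eq:test} now bounds $\|a_-\|_{L^1}$ and $\sigma(\bar Q)$.

Testing with $\phi(t)=\exp(\kappa t\Delta)\psi$, for smooth $\psi\ge0$, gives $\int\psi\,du_0\le C\|\psi\|_\infty$. Together with $U\ge-C$, this bounds $|u_0|$. Inserting $\phi(t)=\int_0^tg$ in the definition of $\sigma$ gives $|\int_Qug|\le C\|g\|_{L^1(0,T)}$. So the spatial means of $u$ are bounded, and Poincar\'e's inequality completes the estimate.

In $Q$ we have $\partial_tu+\kappa\Delta u=\sigma-a$. Thus, for fixed $\delta$, the spatial mollifications $\eta_\delta*u$ are bounded in $BV(Q)$. Since $\|u-\eta_\delta*u\|_{L^r}\le C\delta$, compactness follows.
\end{proof}

\subsection{Compactness}
The next lemma will be applied on $Q$, on $\Omega$, and on $Q\times\Omega$.

\begin{lemma}\label{lem:young}
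Let $\M$ be admissible on $X$. Let $\Pi_n$ be finite nonnegative measures on $X\times\R^{1+d}$ whose marginals on $X$ converge weakly to $\lambda$, with
\[
\sup_n\int(|a|+|p|^r+|e|)\,d\Pi_n<\infty .
\]
Along a subsequence, $\Pi_n\to\Pi=\lambda\otimes\pi_x$ narrowly. Set $Z=\int\M\,d\pi_x$ and $\Xi=(A,P)=\int\zeta\,d\pi_x$.
\begin{enumerate}
\item $G(Z)$, $G^*(\Xi)$, $A$ and $|P|^r$ belong to $L^1(\lambda)$. For nonnegative $g\in C(X)$,
\[
\int g\M\,d\Pi_n\to\int gZ\,d\lambda,\qquad\int gp\,d\Pi_n\to\int gP\,d\lambda,
\]
and $\limsup_n\int ga\,d\Pi_n\le\int gA\,d\lambda$.
\item Suppose that $\limsup_n\int e\,d\Pi_n\le\int\ip{Z,\Xi}\,d\lambda$. Then
\[
\lim_n\int e\,d\Pi_n=\int e\,d\Pi=\int\ip{Z,\Xi}\,d\lambda,
\]
and $\M(x,\zeta)=Z(x)=\M(x,\Xi(x))$ for $\Pi$-almost every $(x,\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The measures are tight. By (M2), the functions $\M$, $p$ and $a_+$ are uniformly integrable. So (1) follows from lower semicontinuity of nonnegative integrands and Jensen's inequality.

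As $e$ is bounded below, $\int e\,d\Pi\le\liminf_n\int e\,d\Pi_n$. For almost every $x$,
\[
\int e\,d\pi_x-\ip{Z,\Xi}=\frac12\iint\ip{\M(x,\zeta)-\M(x,\zeta'),\zeta-\zeta'}\,d\pi_x\,d\pi_x\ge0 .
\]
Under the hypothesis of (2), all these inequalities are equalities. By (M1), $\M(x,\cdot)=Z(x)$ holds $\pi_x$-almost everywhere. Integrating (M1) now gives $\ip{Z-\M(x,\zeta'),\Xi-\zeta'}\ge0$ for every $\zeta'$. Choose $\zeta'=\Xi-h\xi$ with $\xi$ arbitrary, divide by $h$, and let $h\downarrow0$. This yields $Z=\M(x,\Xi)$.
\end{proof}

We also use a standard consequence of Brouwer's theorem: a continuous vector field $\mathcal F$ on a Euclidean space has a zero if the set $\{v:\mathcal F(v)\cdot v\le0\}$ is bounded.

\begin{prop}\label{prop:wp}
For every admissible $\M$ on $[0,1]^d$ and every $\kappa\in[0,\nu]$, a weak solution exists. The fields $z$ and $\ip{z,\zeta}$ and the number $\int m_0\,du_0$ are unique. If $\kappa=0$, then $u$ is unique on $\{m>0\}$.
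\end{prop}

\begin{proof}
\emph{Step 1: Existence.} Let $V_n$ be increasing finite-dimensional spaces whose union is dense in $\{\phi\in C^2(\bar Q):\phi(T)=0\}$. For $v\in V_n$, put
\[
u=u_T+v,\qquad a=-\partial_tu-\kappa\Delta u,\qquad u_0=u(0),\qquad z=\M(x,a,\nabla u).
\]
This is a subsolution. Define $\mathcal F(v)\in V_n$ by
\[
\mathcal F(v)\cdot\phi=\int_Q\ip{z,(-\partial_t\phi-\kappa\Delta\phi,\nabla\phi)}-\int m_0\phi(0),\qquad\phi\in V_n .
\]
Then $\mathcal F(v)\cdot v=\int_Q\ip{z,\zeta}+\cT_\kappa(z)-\int m_0\,du_0$. By Lemma \ref{lem:apriori}, $\mathcal F$ has a zero $v_n$. It satisfies \eqref{eq:energy}, and \eqref{eq:flow} for $\phi\in V_n$.

Pass to a subsequence along which $u^n\to u$ in $L^1$ and $u_0^n\to u_0$ weakly. Apply Lemma \ref{lem:young} on $[0,T]\times[0,1]^d$ to the images of Lebesgue measure under $(t,x)\mapsto(t,x,\zeta^n)$. Then $P=\nabla u$, the triple $(u,A,u_0)$ is a subsolution, and $Z$ is a flow. Lemma \ref{lem:pair} gives
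\[
\lim_n\int_Q\ip{z^n,\zeta^n}=\int m_0\,du_0-\cT_\kappa(Z)\le\int_Q\ip{Z,\Xi}.
\]
By Lemma \ref{lem:young}(2), we have found a weak solution.

\emph{Step 2: Uniqueness of the flow.} Given two weak solutions, add their identities \eqref{eq:energy} and subtract the two mixed inequalities from Lemma \ref{lem:pair}. This gives $\int_Q\ip{z_1-z_2,\zeta_1-\zeta_2}\le0$. By (M1), $z_1=z_2=z$ and $\ip{z,\zeta_1}=\ip{z,\zeta_2}$. Then \eqref{eq:energy} determines $\int m_0\,du_0$.

\emph{Step 3: Uniqueness of the value.} Let $\kappa=0$. Then $\partial_tu_i$ is a finite measure in $Q$, and \eqref{eq:sub} is equivalent to
\[
\partial_tu_i+a_i\ge0\text{ in }Q,\qquad u_i(T-)\le u_T,\qquad u_{i,0}\le u_i(0+).
\]
Choose a bounded $\beta\in C^1(\R)$ with $0\le\beta'\le1$ that vanishes exactly on $(-\infty,0]$. Set
\[
v=u_1+\tfrac tT\beta(u_2-u_1),\qquad\gamma=\tfrac tT\beta'(u_2-u_1)\in[0,1],
\]
\[
a_v=(1-\gamma)a_1+\gamma a_2-\tfrac1T\beta(u_2-u_1).
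\]
As a function of $u_1$ and $u_2$, $v$ is nondecreasing in each. The chain rule for $BV$ functions of $t$ therefore gives $\partial_tv+a_v\ge0$. Also $v(T-)\le u_T$, $v(0+)=u_1(0+)$, and $\nabla v=(1-\gamma)\nabla u_1+\gamma\nabla u_2$. Since $G^*$ is convex and nondecreasing in $a$, the triple $(v,a_v,u_{1,0})$ is a subsolution. By Lemma \ref{lem:pair} and Step 2,
\[
\int m_0\,du_{1,0}-\cT_0(z)\le\int_Q\ip{z,\zeta_1}-\frac1T\int_Qm\,\beta(u_2-u_1).
\]
With \eqref{eq:energy}, this shows $u_2\le u_1$ on $\{m>0\}$. The reverse inequality follows by symmetry.
\end{proof}

\subsection{Cell problem}
From now on $\M$ is the map \eqref{eq:M}. Let $\D$ be the space of $\chi\in C(\Omega)$ for which $y\mapsto\chi(\tau_y\omega)$ is smooth and all derivatives at $y=0$ are continuous in $\omega$. We denote these derivatives by $\nabla\chi$, $\Delta\chi$, and so on. With the supremum norm on derivatives up to order two, $\D$ is separable. Invariance of $\PP$ gives $\E\nabla\chi=0$.

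\begin{defi}
A \emph{stationary flow} is a random pair $Z=(\mu,J)$ with $\E G(Z)<\infty$ and
\begin{equation}\label{eq:sflow}
\E[\nu\mu\Delta\chi+J\cdot\nabla\chi]=0\qquad\text{for all }\chi\in\D .
\end{equation}
A \emph{stationary subsolution} for $\bar\zeta=(\bar a,\bar p)$ is a pair $\Xi=(A,P)\in L^1(\PP)\times L^r(\PP)^d$ with $\E G^*(\Xi)<\infty$ and $\E P=\bar p$, such that for all nonnegative $\chi\in\D$ and all $i,k$,
\begin{equation}\label{eq:ssub}
\E[P_i\partial_k\chi]=\E[P_k\partial_i\chi],\qquad\bar a\,\E\chi+\nu\,\E[P\cdot\nabla\chi]\le\E[A\chi].
\end{equation}
It is a \emph{cell solution} if $Z=\M(\cdot,\Xi)$ is a stationary flow and $\E\ip{Z,\Xi}=\ip{\E Z,\bar\zeta}$. We then call $Z$ a \emph{cell flow}.
\end{defi}

Adding constants shows that the first identity in \eqref{eq:ssub} holds for all $\chi\in\D$. The choice $\chi=1$ gives $\bar a\le\E A$. A cell solution is a weak form of the ergodic game
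\[
\bar a-\nu\dive P+H(P,\mu,\omega)=0,\qquad\nu\Delta\mu+\dive(\mu D_pH)=0,
\]
where $P$ is a gradient with mean $\bar p$.

The following inequality replaces the div-curl lemma. Its proof is given in Section \ref{sec:key} and uses only Lemma \ref{lem:G} and the appendix.

\begin{prop}\label{prop:key}
For every stationary flow $Z$ and every stationary subsolution $\Xi$ for $\bar\zeta$, the pairing $\ip{Z,\Xi}$ is integrable and
\begin{equation}\label{eq:key}
\ip{\E Z,\bar\zeta}\le\E\ip{Z,\Xi}.
\end{equation}
\end{prop}

\begin{prop}\label{prop:cell}
Every $\bar\zeta\in\R^{1+d}$ has a cell solution, and its flow $Z$ is unique. The map $\bar\M(\bar\zeta)=\E Z$ is admissible. Two cell flows with the same mean coincide.
\end{prop}

\begin{proof}
\emph{Step 1: Bounds.} Let $\Xi$ be a stationary subsolution for $\bar\zeta$, and let $Z=\M(\cdot,\Xi)$. Suppose that $e=\ip{Z,\Xi}$ is integrable with $\E e\le\ip{\E Z,\bar\zeta}$. Then (M2) and Young's inequality give $\E|e|\le C$. Taking $n=1$ in \eqref{eq:Gstar} gives $A+c|P|^r\le C(e+C)$. Since $\E A\ge\bar a$, we obtain $\E|A|+\E|P|^r\le C$. The constants are locally uniform in $\bar\zeta$.

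\emph{Step 2: Limits.} Let $\Xi_n$ be as in Step 1, with $\bar\zeta_n\to\bar\zeta$. Suppose that, for each $\chi$ in a dense subset of $\D$, the pair $Z_n$ satisfies \eqref{eq:sflow} for large $n$. Apply Lemma \ref{lem:young} on $\Omega$ to the images of $\PP$ under $\omega\mapsto(\omega,\Xi_n)$. The limit $\Xi$ is a stationary subsolution for $\bar\zeta$, the limit $Z$ is a stationary flow, and $\E Z_n\to\E Z$ along the subsequence. By Proposition \ref{prop:key},
\[
\limsup_n\E\ip{Z_n,\Xi_n}\le\ip{\E Z,\bar\zeta}\le\E\ip{Z,\Xi}.
\]
By Lemma \ref{lem:young}(2), $\Xi$ is a cell solution with flow $Z$.

\emph{Step 3: Existence.} Exhaust a dense subspace of $\D$ by finite-dimensional spaces $\D_n$. Let $W_n=\{(-\nu\Delta\chi,\nabla\chi):\chi\in\D_n\}\subset L^2(\PP)^{1+d}$. For $\xi\in W_n$, the pair $\bar\zeta+\xi$ is a stationary subsolution. Define $\mathcal F$ on $W_n$ by $\mathcal F(\xi)\cdot\xi'=\E\ip{\M(\cdot,\bar\zeta+\xi),\xi'}$. The condition $\mathcal F(\xi)\cdot\xi\le0$ is the hypothesis of Step 1. So $\mathcal F$ has a zero, and Step 2 applies to these zeros.

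\emph{Step 4: Admissibility.} For cell solutions with data $\bar\zeta_1,\bar\zeta_2$, Proposition \ref{prop:key} gives
\[
0\le\E\ip{Z_1-Z_2,\Xi_1-\Xi_2}\le\ip{\E Z_1-\E Z_2,\bar\zeta_1-\bar\zeta_2}.
\]
If the right side vanishes, (M1) gives $Z_1=Z_2$ and $\ip{Z_1,\Xi_1}=\ip{Z_2,\Xi_2}$. This proves both uniqueness claims, as well as (M1) for $\bar\M$. Continuity follows from Step 2. Finally, Jensen's inequality and $\bar a\le\E A$ give
\[
G(\E Z)+G^*(\bar\zeta)\le\E[G(Z)+G^*(\Xi)]\le C_1(\ip{\E Z,\bar\zeta}+C_1).\qedhere
\]
\end{proof}

\subsection{Homogenized Hamiltonian}\label{sec:hom}
Fix $\bar p$ and write $\bar\M(\bar a,\bar p)=(\bar m,\bar j)$ and $\bar e=\bar m\bar a-\bar j\cdot\bar p$. The function $\bar a\mapsto\bar m$ is continuous and nondecreasing. It is strictly increasing where it is positive, by the equality case of (M1).

If $\bar a\le-\max_\omega H(\bar p,0,\omega)$, the constant pair $(\bar a,\bar p)$ is a cell solution with $Z=0$, so $\bar m=0$. For $\bar a>0$, (M2) and Young's inequality give
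\[
c\,\bar a^{q'}\le\bar e+C\le2\bar m\bar a+C(\bar p),
\]
so $\bar m\to\infty$ as $\bar a\to\infty$. Each $\bar m>0$ therefore comes from exactly one $\bar a$, and we define
\[
\bar H(\bar p,\bar m)=-\bar a,\qquad\bar b(\bar p,\bar m)=-\bar j/\bar m .
\]
These functions are continuous on $\R^d\times(0,\infty)$. We let $-\bar H(\bar p,0)$ be the largest $\bar a$ with $\bar m=0$, and put $\bar b(\bar p,0)=0$. With these definitions, $\bar\M$ is the map \eqref{eq:M} with $\bar H,\bar b$ in place of $H,D_pH$.

\section{Proof of Corollary \ref{cor:main}}\label{sec:cor}

Put $g(m,\omega)=mf(m,\omega)-\int_0^mf(n,\omega)\,dn$, so that $|g|\le C(1+m^q)$. Let $z=(m,j)=\M(\omega,\zeta)$. Then $a+H_0(p)\le f(m)$, with equality if $m>0$. Convexity gives, for every $z'$ with nonnegative mass,
\begin{equation}\label{eq:subdiff}
\ell(z',\omega)\ge\ip{z',\zeta}-g(m,\omega),\qquad\text{with equality for }z'=z .
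\end{equation}
For any flow $z'$ with viscosity $\eps\nu$, Lemma \ref{lem:pair} and \eqref{eq:energy} then yield
\[
\mathcal A_\eps(z')\ge\int m_0\,du^\eps_0-\int_Qg(m^\eps,\tau_{x/\eps}\omega)=\mathcal A_\eps(z^\eps).
\]

Now let $Z=(\mu,J)$ be the cell flow for $\bar\zeta$. By \eqref{eq:subdiff} and Proposition \ref{prop:key},
\[
\Lambda(\bar z')\ge\ip{\bar z',\bar\zeta}-\E g(\mu,\cdot),\qquad\text{with equality for }\bar z'=\E Z .
\]
The same argument therefore shows that the flow of \eqref{eq:hom} minimizes $\mathcal A$, with value $\int m_0\,du_0-\int_Q\E g(\mu,\cdot)$. The minimal values converge by parts (2) and (3) of Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:main}}

Part (1) follows from Propositions \ref{prop:wp} and \ref{prop:cell}.

\subsection{Proof of the convergence}
By the ergodic theorem \cite[Theorem 7.2]{JKO} and separability of $C(\Omega)$, almost every $\omega_0$ has the property that
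\begin{equation}\label{eq:erg}
g_\eps(x):=g(\tau_{x/\eps}\omega_0)\stackrel{*}{\rightharpoonup}\E g\quad\text{in }L^\infty((0,1)^d)\qquad\text{for all }g\in C(\Omega).
\end{equation}
For periodic media, every $\omega_0$ has this property. Fix such an $\omega_0$, a sequence $\eps\to0$, and weak solutions $(u^\eps,a^\eps,u_0^\e␣ps)$ with flows $z^\eps$.

\emph{Step 1: Extraction.} By Lemma \ref{lem:apriori}, along a subsequence, $u^\eps\to u$ strongly in $L^1(Q)$ and weakly in $L^r(W^{1,r})$, and $u_0^\eps\to u_0$ weakly. Let $X=[0,T]\times[0,1]^d\times\Omega$, and let $\Pi^\eps$ be the image of Lebesgue measure under
\[
(t,x)\mapsto\big(t,x,\tau_{x/\eps}\omega_0,\,a^\eps(t,x),\nabla u^\eps(t,x)\big).
\]
By \eqref{eq:erg}, the marginals on $X$ converge to $dt\,dx\,d\PP$. Lemma \ref{lem:young} provides a limit $\Pi$ and fields $Z=(\mu,J)$ and $\Xi=(A,P)$ on $X$. We have $\E P=\nabla u$, and $z^\eps\rightharpoonup z:=\E Z$ in $L^q\times L^s$.

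\emph{Step 2: Macroscopic equations.} Passing to the limit in \eqref{eq:flow} and using Jensen's inequality, we see that $z$ is a flow with viscosity $0$. Also $\cT_{\eps\nu}(z^\eps)\to\cT_0(z)$.

By Lemma \ref{lem:young}(1), the triple $(u,\E A,u_0)$ satisfies \eqref{eq:sub} with $\kappa=0$. Let $\sigma^{ac}$ be the density of the absolutely continuous part of its defect, and set
\[
a=\E A-\sigma^{ac},\qquad\zeta=(a,\nabla u).
\]
Then $(u,a,u_0)$ still satisfies \eqref{eq:sub}, and $a$ is the density of the absolutely continuous part of the measure $-\partial_tu$. Since $G^*(\zeta)\le\E G^*(\Xi)$, this triple is a subsolution.

\emph{Step 3: Microscopic equations.} Let $\chi\in\D$ and $\varphi\in C_c^\infty((0,T)\times(0,1)^d)$. Testing \eqref{eq:flow} with $\phi=\eps\varphi\chi_\eps$ gives, in the limit,
\[
\int_Q\varphi\,\E[\nu\mu\Delta\chi+J\cdot\nabla\chi]=0 .
\]
With the same $\phi$, the identity $\int_Q\partial_iu^\eps\partial_k\phi=\int_Q\partial_ku^\eps\partial_i\phi$ gives
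\[
\int_Q\varphi\,\E[P_i\partial_k\chi-P_k\partial_i\chi]=0 .
\]
Now let $\varphi,\chi\ge0$, and test \eqref{eq:sub} with $\varphi\chi_\eps$:
\[
\int_Qu^\eps\chi_\eps\partial_t\varphi+\nu\int_Q\varphi\nabla u^\eps\cdot(\nabla\chi)_\eps\le\int_Qa^\eps\varphi\chi_\eps+O(\eps).
\]
The first term converges by \eqref{eq:erg} and the strong convergence of $u^\eps$. The other two are handled by Lemma \ref{lem:young}(1). We obtain the inequality of measures
\[
-(\E\chi)\,\partial_tu+\nu\,\E[P\cdot\nabla\chi]\le\E[A\chi].
\]
Compare absolutely continuous parts and use the separability of $\D$. For almost every $(t,x)$, it follows that $Z(t,x,\cdot)$ is a stationary flow and that $\Xi(t,x,\cdot)$ is a stationary subsolution for $\zeta(t,x)$.

\emph{Step 4: Identification of the limit.} We apply \eqref{eq:energy}, then Lemma \ref{lem:pair}, then Proposition \ref{prop:key}:
\[
\lim_{\eps\to0}\int e\,d\Pi^\eps=\int m_0\,du_0-\cT_0(z)\le\int_Q\ip{z,\zeta}\le\int_Q\E\ip{Z,\Xi}.
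\]
By Lemma \ref{lem:young}(2), both inequalities are equalities and $Z=\M(\cdot,\Xi)$. Equality in the second forces equality in \eqref{eq:key} for almost every $(t,x)$. So $\Xi(t,x,\cdot)$ is a cell solution for $\zeta(t,x)$, which means $z=\bar\M(\zeta)$. Equality in the first is \eqref{eq:energy}. Thus $(u,a,u_0)$ is a weak solution of \eqref{eq:hom}.

\emph{Step 5: Conclusion.} By Proposition \ref{prop:wp}, the flow $z$, the number $\int m_0\,du_0$, and the restriction of $u$ to $\{m>0\}$ do not depend on the subsequence or on $\omega_0$. This proves part (2).

The continuous function $e$ is bounded below, and $\int e\,d\Pi^\eps\to\int e\,d\Pi$. Hence $e$ is uniformly integrable for the measures $\Pi^\eps$. By (M2), so is $\Phi(t,x,\omega,\M(\omega,\zeta))$, for $\Phi$ as in part (3). Its integrals therefore converge, and the limit is $\int_Q\E\Phi(t,x,\cdot,Z)$ because $\M=Z$ holds $\Pi$-almost everywhere. By Proposition \ref{prop:cell}, $Z$ is determined by $z$, so the whole family converges. \qed

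\subsection{Proof of Proposition \ref{prop:key}}\label{sec:key}
Fix $\Xi=(A,P)$ and $\bar\zeta$. Let $\mathcal P$ be the set of all random pairs $Z$ with $\E G(Z)<\infty$ that satisfy \eqref{eq:key}. The expectation in \eqref{eq:key} makes sense in $[-\infty,\infty)$, because $\ip{Z,\Xi}\le G(Z)+G^*(\Xi)$. In particular, $\ip{Z,\Xi}$ is integrable for $Z\in\mathcal P$.

We say that $Z_n\to Z$ \emph{in action} if $Z_n\to Z$ in $L^1(\PP)$ and the sequence $G(Z_n)$ is uniformly integrable. In that case the positive parts of $\ip{Z_n,\Xi}$ are uniformly integrable. By Fatou's lemma, $\mathcal P$ is closed under convergence in action. We reach every stationary flow by successive limits of this kind, using the convolutions described in the appendix.

\emph{Step 1: Smooth flows.} Let $\mu\in\D$ be positive, let $\Sigma$ be a skew-symmetric matrix with entries in $\D$, and let
\[
J=\bar j+\dive\Sigma+\nu\nabla\mu,\qquad\bar j\in\R^d .
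\]
Then $\E J=\bar j$. Skew-symmetry and the first condition in \eqref{eq:ssub} give $\E[P\cdot\dive\Sigma]=0$. By the second condition,
\[
\E[A\mu-P\cdot J]=\E[A\mu]-\nu\E[P\cdot\nabla\mu]-\bar p\cdot\bar j\ge\bar a\,\E\mu-\bar p\cdot\bar j .
\]
So $(\mu,J)\in\mathcal P$.

\emph{Step 2: Removing the viscosity.} Let $\rho$ be the probability density proportional to $\exp(-\sqrt{1+|y|^2})$. Put $\rho_\delta=\delta^{-d}\rho(\cdot/\delta)$, so that $|\nabla\rho_\delta|\le\rho_\delta/\delta$. For fixed $\delta$, define
\[
S_\pm(\mu,J)=\big(\rho_\delta*\mu,\ \rho_\delta*J\pm\nu(\nabla\rho_\delta)*\mu\big).
\]
For $\mu\ge0$ we have $|(\nabla\rho_\delta)*\mu|\le\delta^{-1}\rho_\delta*\mu$. Lemma \ref{lem:G}(3) and Jensen's inequality give
\[
G(S_\pm Z)\le C_\delta\big(1+\rho_\delta*G(Z)\big).
\]
Averages of translates of a uniformly integrable family are uniformly integrable. Hence $S_\pm$ preserve convergence in action.

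Let $Z$ be a stationary flow, and write $S_-Z=(\mu,I)$. Then $\E G(\mu,I)<\infty$, so $I\in L^s(\PP)^d$. By \eqref{eq:conv}, $I$ is divergence-free. Moreover,
\[
S_+(\mu,I)=\rho_\delta*\rho_\delta*Z,
\]
and this converges to $Z$ in action as $\delta\to0$, again by Jensen's inequality. It therefore suffices to show that $S_+(\mu,I)\in\mathcal P$ for fixed $\delta$.

\emph{Step 3: Correcting the flux and adding mass.} By Lemma \ref{lem:sol}, there are skew-symmetric matrices $\Sigma_n$ with entries in $\D$ such that
\[
I_n=\E I+\dive\Sigma_n\to I\qquad\text{in }L^s(\PP).
\]
The action of $(\mu,I_n)$ may be infinite, since the correction $k_n=I_n-I$ can be large where $\mu$ is small. We add mass to carry it:
\[
\mu_n=\mu+\frac1n+|k_n|^{s/q}.
\]
Then $\mu_n\to\mu$ in $L^q$. By Lemma \ref{lem:G}(1) and (2),
\[
G(\mu_n,I_n)\le C\big(1+G(\mu,I)+|k_n|^s\big).
\]
Thus $(\mu_n,I_n)\to(\mu,I)$ in action. It remains to show that $S_+(\mu_n,I_n)\in\mathcal P$ for fixed $n$.

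\emph{Step 4: Smoothing the mass.} Choose $g_l\in C(\Omega)$ with $g_l\ge1/n$ and $g_l\to\mu_n$ in $L^q$. Since $I_n$ is bounded, $G(g_l,I_n)\le C_n(1+g_l^q)$. So $(g_l,I_n)\to(\mu_n,I_n)$ in action. Finally,
\[
S_+(g_l,I_n)=\big(\rho_\delta*g_l,\ \E I+\dive(\rho_\delta*\Sigma_n)+\nu\nabla(\rho_\delta*g_l)\big)
\]
has the form treated in Step 1. Letting $l\to\infty$, then $n\to\infty$, then $\delta\to0$, we conclude that $Z\in\mathcal P$. \qed

\appendix
\section{Stationary fields}

The facts collected here are standard, see \cite[Chapter 7]{JKO}. For $h\in L^1(\R^d)$ and $g\in L^b(\PP)$ with $1\le b<\infty$, set
\[
(h*g)(\omega)=\int h(y)\,g(\tau_{-y}\omega)\,dy .
\]
Then $\|h*g\|_b\le\|h\|_1\|g\|_b$. If $h$ is smooth with integrable derivatives and $g$ is continuous, then $h*g\in\D$ and $\partial_i(h*g)=(\partial_ih)*g$.

Let $\eta$ be a probability density and $\eta_R=R^{-d}\eta(\cdot/R)$. Then $\eta_R*g\to g$ in $L^b$ as $R\to0$, and $\eta_R*g\to\E g$ in $L^b$ as $R\to\infty$. For continuous $g$, these limits follow from uniform continuity and the ergodic theorem. They extend to all $g$ by density.

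Let $(\mu,J)$ be a stationary flow, and let $h$ be smooth with integrable derivatives. Testing \eqref{eq:sflow} with $\chi=h(-\,\cdot)*g$, for all $g\in C(\Omega)$, gives
\begin{equation}\label{eq:conv}
\sum_i(\partial_ih)*J_i=\nu(\Delta h)*\mu .
\end{equation}
We call $I$ \emph{divergence-free} if $\sum_i(\partial_ih)*I_i=0$ for all $h\in C_c^\infty(\R^d)$. For a matrix field, we write $(\dive\Sigma)_i=\sum_k\partial_k\Sigma_{ik}$.

\begin{lemma}\label{lem:sol}
If $I\in L^s(\PP)^d$ is divergence-free, then $I-\E I$ is a limit in $L^s$ of fields $\dive\Sigma$, where $\Sigma$ is skew-symmetric with entries in $\D$.
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(\R^d)$ be a probability density. For $0<t<R$, the field
\[
V(y)=\int_t^Ry\,\eta_\lambda(y)\,\frac{d\lambda}\lambda
\]
is smooth and compactly supported, and $\dive V=\eta_t-\eta_R$. For $B\in C(\Omega)^d$, set $\Sigma_{ik}=V_k*B_i-V_i*B_k\in\D$. Then
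\[
(\dive\Sigma)_i=(\eta_t-\eta_R)*B_i-\sum_k(\partial_kV_i)*B_k .
\]
As $B\to I$ in $L^s$, the right side tends to $(\eta_t-\eta_R)*I_i$. Letting $t\to0$ and $R\to\infty$ finishes the proof.
\end{proof}

\end{document}
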